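# Full-Sequence Equality of the Chromatic and List Chromatic Numbers of a Random Graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** The list chromatic number $\operatorname{ch}(G)$ is the least $k$ such that $G$ can be properly colored from any assignment of lists of $k$ colors, so $\operatorname{ch}(G)\ge\chi(G)$. Kahn showed that the two numbers are asymptotically equal for $G_n\sim G(n,1/2)$. We prove that they are exactly equal with high probability, as $n\to\infty$ through all integers.

The proof does not determine either number. A conditional moment calculation restricts the overlaps of nearly optimal colorings. Consequently, deleting one vertex creates many essentially different colorings, and these allow other vertices to be exchanged at almost no cost. In this way, deleting $(2+\varepsilon)j\log_2n$ vertices saves $j$ colors, even for $j=1$, and the deleted vertices can be chosen to suit arbitrary lists.

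## Introduction

Suppose that each vertex $v$ of a graph has a list $\mathcal L(v)$ of $k$ colors. The *list chromatic number* $\operatorname{ch}$ is the least $k$ for which a proper coloring from the lists always exists. A graph with $\operatorname{ch}=\chi$ is *chromatic-choosable*.

Erdős, Rubin and Taylor (1980) asked about the list chromatic number of $G_n\sim G(n,1/2)$. Alon (1992) proved that it is $o(n)$, and Kahn proved that it is $(1+o(1))\chi(G_n)$; see Alon (1993). We remove the error term.

**Main theorem (Almost every graph is chromatic-choosable).** *Let $G_n\sim G(n,1/2)$. As $n\to\infty$ through all integers,*
$$\mathbb P\bigl(\operatorname{ch}(G_n)=\chi(G_n)\bigr)\longrightarrow1 .$$

**Origin of the equality.** Give every vertex the same $\chi-2$ colors, together with two of three further colors. A fixed optimal coloring is of little use, because each of its classes may contain all three kinds of list. However, the three further colors can cover almost $6\log_2n$ vertices, while two classes contain only about $4\log_2n$. It suffices to show that deleting the covered vertices lowers $\chi$ by two. Section 5 proves a general statement of this kind.

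### Relation to previous work

Bollobás (1988) found the asymptotic value of $\chi(G_n)$, and we use the refinement of Heckel (2018). Alon, Krivelevich and Sudakov (1999) conjectured that $\operatorname{ch}\sim\chi$ in $G(n,p)$ whenever $np\to\infty$. Wang and Zeng (2026) proved this. The best additive bound known to us at $p=1/2$ is $\operatorname{ch}-\chi=O(n/(\log n)^2)$, which Guo and Wang (2026) prove even for online list coloring. In contrast to our theorem, the cochromatic number lies at least order $n/(\log n)^3$ below $\chi$ (Petkov, 2026).

We use several existing ideas.

- The rate function for partial colorings and the classification of class intersections by size follow Heckel and Panagiotou (2023) and Petkov (2026).
- Combining a weak second-moment bound with concentration goes back to Frieze (1990).
- Heckel and Riordan (2023) describe the special role of the largest independent sets.
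- Gaps in the overlaps of solutions appear in, for example, Achlioptas and Coja-Oghlan (2008), and comparisons between prescribed and fresh random constraints appear in Friedgut (1999).
- Section 6 is a weighted form of Kahn's argument.

### Proof strategy

Along a subsequence, $\chi(G_n)$ fluctuates by $n^{1/2-o(1)}$ (Heckel and Riordan, 2023), so estimates of its value cannot detect a single color. We instead compare a graph with its own subgraphs and prove three statements.

- **(A)** Two nearly optimal colorings are almost identical or overlap very little outside their largest classes. A large family of the second kind contains a coloring that is well distributed with respect to the lists (Sections 2–3).
- **(B)** Deleting a typical vertex enlarges such a family by a power of $n$. Exchanging a typical vertex for another shrinks it by only a constant factor (Section 4).
- **(C)** Deleting $(2+\varepsilon)j\log_2n$ suitable vertices saves $j$ colors (Section 5).

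Sections 6–7 apply (A) and (C) to arbitrary lists. The longer counting arguments are in the appendices.

## Notation and counting conventions

Write $G=G_n$ and $V=[n]$, and abbreviate "with high probability" to whp. Put
$$L=\log n,\qquad \kappa=\frac2{\log2},\qquad a=\kappa L,\qquad u=a-2\log_2\log_2n+2\log_2\frac e2,\qquad b=\Bigl\lfloor u-\frac25\Bigr\rfloor .$$
It suffices to prove the theorem along a subsequence of any given subsequence. We therefore assume that
$$u-b-1\longrightarrow x\in[-3/5,\,2/5].$$

The *deficit* of a set $S$ is $d(S)=u-|S|$. A *packing* is a family of disjoint nonempty sets of size at most $u+2$. A class is a *top* class if it has more than $b$ vertices, and a *lower* class otherwise. For a partition $C$, let $\Lambda(C)$ be the union of its top classes.

Two sets are *close* if they share at least $0.95a$ vertices. Let $S^+$ consist of $S$ and all vertices with at least $0.95a$ nonneighbors in $S$. If $S$ is a class and $v\in S^+\setminus S$, we call both $v$ and the pair $(v,S)$ *movable*.

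Fix a sufficiently small absolute constant $\gamma>0$, and put
$$s=\lceil n^{1-\gamma}\rceil,\qquad k_0=\lfloor\mathbb E\chi(G)\rfloor,\qquad I=[k_0-s,\,k_0+2s].$$
Vertex exposure gives
$$\mathbb P(|\chi(G)-k_0|\ge s)\le 2\exp(-n^{1-2\gamma}).\tag{0.1}$$
Heckel (2018) proves that $n/\chi(G)=2\log_2n-2\log_2\log_2n-2+o(1)$ whp. Hence
$$n/k=u-\kappa+o(1)\qquad(k\in I).\tag{0.2}$$

## 1. Independent-set counts and probability inequalities

This section records the facts about independent sets that we need. We use the inequalities of Chernoff, Azuma and Harris freely, together with the following four.

1. *Janson* (see Janson, Łuczak and Ruciński, 2000). Let $X$ count the independent members of a family of sets. Let $\Delta$ be the expected number of ordered pairs of independent members, possibly equal, that share at least two vertices. Then $\operatorname{Var}X\le\Delta$ and $\mathbb P(X\le\mathbb EX-t)\le e^{-t^2/(2\Delta)}$.
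2. *Talagrand* (1995). Let $\mathcal A,\mathcal B\subseteq\{0,1\}^H$. Suppose that each $y\in\mathcal A$ has a unit vector $\alpha\ge0$ with $\sum_{w:y_w\ne y'_w}\alpha_w\ge t$ for all $y'\in\mathcal B$. Then $\mathbb P(\mathcal A)\mathbb P(\mathcal B)\le e^{-t^2/4}$.
3. *Freedman* (1975). A martingale with increments at most $B$ and total conditional variance at most $v$ ever rises by $t$ with probability at most $e^{-t^2/(2v+Bt)}$.
4. *Feige* (2006). A sum of $t$ independent nonnegative variables of mean $m$ is at most $(t+1)m$ with probability at least $1/13$.

Put $\mu_t=n^t2^{-\binom t2}/t!$. Stirling's formula and the ratio $\mu_{t-1}/\mu_t=t2^{t-1}/n$ give, for $t=u-d$,
$$\log\mu_t=(1+d+o(1+|d|))L\quad(-2\le d\le2\sqrt L),\qquad \mu_t\le n^{d+2}\quad(1\le t\le u+2).\tag{1.1}$$
For fixed $C$ and $m\ge n^{0.99}$, log-convexity of the summands gives
$$\sum_{2\le r\le0.95a}a^{Cr}2^{\binom r2}m^{-r}=O(a^{2C}m^{-2}).\tag{1.2}$$
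For $|S|\le a$ and $v\notin S$, the binomial tail bound gives
$$\mathbb P(v\in S^+)\le n^{-1.42}.\tag{1.3}$$

**Lemma 1.1 (Counts).** *The following hold whp.*

*(i) No independent set has more than $u+2$ vertices. At most $n^{0.9}$ independent sets of size greater than $b$ share two or more vertices with another such set.*

*(ii) For every $\Lambda\subseteq V$ and every $y$, the number of independent $b$-sets with fewer than $y$ vertices in $\Lambda$ exceeds its expectation by at most $n^{1.96}$.*

*(iii) Let $|A|\ge n^{0.8}$ and $2\le\tau\le2\log_2|A|-10\log_2a$. For every partition of $A$ into parts of size at most $a$, at least $\frac14\binom{|A|}\tau2^{-\binom\tau2}$ independent $\tau$-subsets of $A$ meet each part at most once.*

The *excess* of a family $T_1,\dots,T_j$ is $\sum|T_i|-|\bigcup T_i|$.

**Lemma 1.2 (Sparsity and closure).** *For fixed $0<\xi\le1/200$ there is a constant $C_\xi$ such that whp the following hold for every integer $2\le d\le2\sqrt L$.*

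*(i) Any $j$ pairwise nonclose independent sets of deficit at most $d$, where $1\le j\le e^{-C_\xi d}n/a$, have excess less than $\xi ja$.*

*(ii) Let $X\subseteq H\subseteq V$ and $|X|\le\frac12\xi e^{-C_\xi d}n$. There are a set $Z$ with $X\subseteq Z\subseteq H$ and $|Z|\le3|X|/\xi$, and at most $n$ independent subsets of $H$ called centers, with the following property. Every independent subset of $H$ with deficit at most $d$ and at least $3\xi a$ vertices in $Z$ is contained in $Z$ and close to a center. The set $Z$ and the centers depend only on $X$, $d$ and $G[H]$.*

Appendix A proves both lemmas. We call $Z$ the *closure* of $X$.

## 2. Top classes and the conditional first moment

Top classes can be so scarce that their packings behave very differently from their expected number. This section treats those packings as given and averages only over the lower classes. Throughout, $k\in I$.

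Put $\psi(\lambda)=-(1-\lambda)\log(1-\lambda)$, so that $\lambda^2/2\le\lambda-\psi(\lambda)\le\lambda^2$. By (1.1), the expected number of packings of $\lambda k$ independent $(b+1)$-sets is
$$\exp\{n(\psi(\lambda)-\lambda+x\lambda/\kappa)+o(n)\}.\tag{2.1}$$
Let $\lambda_*$ be the largest $\lambda\in[0,1]$ for which the coefficient of $n$ is nonnegative. Then $\lambda_*=0$ if $x\le0$, and $0<\lambda_*\le2x/\kappa<0.28$ otherwise.

A packing of top classes is *admissible* if it has at most $(\lambda_*+o(1))k_0$ members, of which at most $n^{0.9}$ have size greater than $b+1$. Here $o(1)$ is a fixed sequence that decays sufficiently slowly. By (2.1) and Lemma 1.1(i), whp every packing of independent top classes is admissible.

Write a partition of $V$ as $C=(M,P)$, where $M$ contains the top classes and $P$ the lower classes. Let $e(P)$ count the pairs inside classes of $P$. Define
$$Y_k(M)=\sum_P2^{-e(P)},\qquad \pi_M(P)=\frac{2^{-e(P)}}{Y_k(M)},\qquad X_k=\sum_MY_k(M).$$
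The first sum is over partitions of $V\setminus\bigcup M$ into $k-|M|$ lower classes. The last is over packings of top classes that are independent in $G$. Thus $X_k>0$, and $X_k$ can only decrease when edges are added.

Since $kb\ge n$, the lower classes always have room for the vertices to be covered. We may dissolve one lower class into the others. We may also turn a top class $S$ into a lower one by moving $O(1)$ of its vertices. These operations give
$$Y_{k+1}(M)\le e^{O(a^2)}Y_k(M),\qquad Y_k(M\cup\{S\})\le e^{O(a^2)}Y_k(M).\tag{2.2}$$

**Lemma 2.1 (The lower profile).** *Let $M$ be admissible and $k'=k-|M|$. There is a distribution $(p_i)_{i\ge0}$, depending only on $k'$ and $|\bigcup M|$, with the following properties.*

*(i) Let $\sigma\ge n^{0.99}$. With $\pi_M$-probability at least $1-e^{-\sigma^2/n}$, there are $k'p_i\pm\sigma$ classes of size $b-i$ for every $i$.*

*(ii) The mass $p_0$ is at least an absolute constant, and $\sum_ip_ie^{\theta i}=O_\theta(1)$ for every $\theta$.*

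*(iii) Let $\bar m$ be the mean of $p$, and let $E(\beta)$ be the maximum of $\sum_i p_i'(\bar m-i)$ over $0\le p'\le p$ of total mass $\beta$. Then $\kappa\psi(\beta)-E(\beta)$ is nonnegative on $[0,1]$, and is bounded away from zero on compact subsets of $(0,1)$.*

Call a coloring $(M,P)$ *$\sigma$-regular* if $M$ is admissible, $P$ satisfies the estimate in (i), and there are at most $\sigma$ movable pairs.

For two partitions, let $e^-(C,C')$ count the vertex pairs that lie in one class of each, at least one of these two classes being lower.

**Lemma 2.2 (Weighted counting).** *Consider only partitions with admissible top classes.*

*(i) Let $\mathcal Q$ be a set of $r$-tuples of partitions with $k_1,\dots,k_r$ classes, and let $N_{\mathcal Q}$ count those consisting of proper colorings. Then*
$$\mathbb E\frac{N_{\mathcal Q}}{X_{k_1}\cdots X_{k_r}}\le\max_{M_1,\dots,M_r}\mathbb E\Bigl[\mathbf 1_{\mathcal Q}\prod_{i<l}2^{e^-(C_i,C_l)}\Bigr],$$
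*where $C_i=(M_i,P_i)$ and the $P_i\sim\pi_{M_i}$ are independent.*

*(ii) If each $N_C\ge0$ is a decreasing function of $G$, then*
$$\mathbb E\Bigl[X_k^{-1}\sum_{C\text{ proper}}N_C\Bigr]\le\max_C\mathbb E[N_C\mid C\text{ proper}].$$

*Proof.* Once the members of the $M_i$ are independent, the $P_i$ require at least $\sum_i e(P_i)-\sum_{i<l}e^-(C_i,C_l)$ further nonedges. Imposing these nonedges can only increase the denominators. Sum over the $P_i$ and then over the $M_i$. The last sum cancels the denominators, which proves (i). For (ii), apply Harris's inequality conditionally on $C$ being proper, and then use (i) with $r=1$. ∎

A *cell* of two partitions is an intersection of two classes that has size at least two. It is *large* if the classes are close. Using fixed, sufficiently slowly decaying error terms, we call $C$ and $C'$

- *far* if they have $o(k)$ large cells and $|\Lambda(C)\cap\Lambda(C')|=|\Lambda(C)||\Lambda(C')|/n+o(n)$;
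- *linked* if $\lambda_*>0$, they share $(\lambda_*-o(1))k_0$ top classes, and they have $o(k)$ other large cells.

**Lemma 2.3 (Pairs).** *There is an absolute $\delta_0>0$ such that the following hold. Let $n^{0.99}\le\sigma\le n^{1-\gamma/3}$, and consider pairs of $\sigma$-regular colorings with $k,\tilde k\in I$ classes, where $|k-\tilde k|\le\sigma$.*

*(i) The expected number of pairs with at most $(1-\delta_0)k$ large cells that are neither far nor linked is $o(1)$.*

*(ii) Let $N$ count the pairs with more than $(1-\delta_0)k$ large cells and $|C'\setminus C|\ge\sigma a^{10}$. Then $\mathbb E[N/X_k]\le e^{-\sigma}$.*

*(iii) Let $N$ count the far or linked pairs with $e^-(C,C')\ge t$. Then $\mathbb E[N/(X_kX_{\tilde k})]\le\exp(n^{0.7}-t/a^2)$.*

Appendix B proves Lemmas 2.1 and 2.3.

## 3. The structure of nearly optimal colorings

This section proves (A). We first bound $X_k$, so that the weighted estimates become statements about all colorings.

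**Proposition 3.1.** *Whp, $X_k\le\exp(sa^3)$ for every $k\in I$.*

*Proof.* Put $k=k_0-s$ and $X=X_k$. By (2.2), it suffices to show that $X<1$ whp. Suppose instead that $\mathbb P(X\ge1)$ is bounded away from zero along a subsequence.

Sample $G$. Choose an independent top packing $M$ with probability $Y_k(M)/X$, and then choose $P\sim\pi_M$. Obtain $G^*$ by deleting all edges inside classes of $P$.

Given $(M,P)$, the pairs outside the members of $M$ have a product law tilted by the increasing function $1/X$. Harris's inequality and (1.3) show that whp there are at most $n^{0.6}$ movable pairs. Thus $(M,P)$ is whp an $n^{0.99}$-regular coloring of $G^*$.

Call a set $T$ with $b<|T|\le u+2$ *new* if it is independent in $G^*$ but not in $G$. Every component of $G[T]$ then lies in a class of $P$. A given vertex lies in the class of $P$ containing a specified earlier vertex with conditional probability at most $2a/n$. Hence the expected number of new sets close to no class of $P$ is at most
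$$\sum_{b<t\le u+2}\mu_t\Bigl[\exp\Bigl(\sum_{2\le r\le0.95a}a^r2^{\binom r2}(2a/n)^{r-1}\Bigr)-1\Bigr]\le n^{0.4+o(1)}.$$
A new set close to a class of $P$ contains a movable vertex. So whp any packing contains at most $2n^{0.6}$ new sets. In that case (2.2) gives
$$X(G)\le X(G^*)\le X(G)\exp(n^{0.65}).$$

Let $N$ count the $n^{0.99}$-regular colorings with $k$ classes, and put $\Phi=\mathbf 1_{X\ge1}N/X$. By the definition of the sampling,
$$\mathbb E\Phi=\mathbb E\Bigl[\frac{X(G)}{X(G^*)};\ X(G^*)\ge1,\ (M,P)\text{ is regular in }G^*\Bigr]\ge\exp(-n^{0.7}).$$
At most $\exp(O(n^{0.99}a^{12}))$ partitions differ from a given one in fewer than $n^{0.99}a^{10}$ classes, and $\mathbb E[N/X]\le1$. Lemma 2.3 covers every other pair. Therefore $\mathbb E\Phi^2\le\exp(n^{0.994})$, and Cauchy–Schwarz gives
$$\mathbb P(\chi(G)\le k_0-s)\ge\exp(-n^{0.995}).$$
This contradicts (0.1). ∎

From now on, $\sigma=n^{1-\gamma/3}$. A coloring is *nearly optimal* if its number of classes lies in $I$. Two colorings are *near* if each has at most $n^{1-\gamma/4}$ classes absent from the other.

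**Proposition 3.2 (Three possible overlaps).** *Whp, every nearly optimal coloring is $\sigma$-regular, and any two are near, linked or far. In the last two cases, $e^-(C,C')\le\sigma$.*

*Proof.* Order the classes of a fixed partition, and divide the pairs $(v,S)$ according to whether the class of $v$ precedes $S$. Within each group, the movability events are independent. By (1.3), more than $\sigma$ of them occur with probability at most $e^{-\sigma}$.

Lemmas 2.1–2.3 now bound the weighted expectation of every kind of exception by $\exp(-\Omega(n^{1-2\gamma/3}))$. Apply Markov's inequality and Proposition 3.1. ∎

Thus two nearly optimal colorings share $(1-o(1))k_0$, $(\lambda_*+o(1))k_0$ or $o(k_0)$ classes. Call a family *separated* if any two members share fewer than $k_0/2$ classes. Call it *strongly separated* if any two share fewer than $\lambda_*k_0/2$. When $\lambda_*=0$, we let "strongly separated" mean "separated".

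On the event of Proposition 3.2, a separated family has no near pair, and all pairs in a strongly separated family are far. Both properties survive changes to $o(k_0)$ classes of each member, provided the members remain nearly optimal colorings.

### Distribution with respect to a list assignment

A *test* is a triple $(U,f,\delta)$ with $U\subseteq V$, $f:V\to\{0,1,\frac12,\dots,\frac1n\}$ and $\delta\in\{\frac1n,\frac2n,\dots,1\}$. We require that either $U=\varnothing$ or $f$ vanishes on at least $0.9n$ vertices outside $U$.

For a coloring $C$, put $A=V\setminus\Lambda(C)$ and $\eta=|U\cap A|/|A|$. A class $S$ of size $b$ is *suitable* if
$$\sum_{v\in S}f(v)\le\frac{b+1}{|A|}\sum_{v\in A}f(v)\bigl(1-\delta\mathbf 1_U(v)\bigr),\tag{3.1}$$
and, when $\delta=1$, also $S\cap U=\varnothing$. The coloring *passes* the test if its number of suitable classes is at least
$$c_0k_0e^{-39\delta^2\eta a}-n^{1-\gamma/20}.\tag{3.2}$$
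Here $c_0>0$ is a small absolute constant, independent of $\gamma$.

**Proposition 3.3 (Passing tests).** *Whp, for any collection of at most $n$ tests, every separated family of $n^2$ nearly optimal colorings has a member that passes them all.*

*Proof.* Fix a test and an admissible $M$, so that $|A|\ge0.72n$. Modify the uniform distribution on $A$ by removing a fraction $\delta$ of the mass on $U$ and spreading it evenly over the zeros of $f$ in $A\setminus U$. The $\chi^2$ bound shows that the relative entropy of this distribution is at most $3\delta^2\eta$.

By Feige's inequality, $b$ independent samples from the modified distribution meet the conditions for suitability with probability at least $1/13$. The change-of-measure inequality
$$\mathbb P(\mathcal E)\ge\exp\{-(D_{\rm KL}(\mathbb Q\Vert\mathbb P)+\log2)/\mathbb Q(\mathcal E)\}$$
shows that a uniform $b$-subset of $A$ is suitable with probability at least $2^{-13}e^{-39\delta^2\eta a}-a^2/|A|$.

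Given its profile, $P\sim\pi_M$ is uniform. By Lemma 2.1(ii) and Azuma's inequality, it has a regular profile and fails the test with probability at most $\exp(-\Omega(n^{1-\gamma/10}))$.

Put $r=\lceil n^{\gamma/9}\rceil$. Apply Lemma 2.2(i) to $r$-tuples of such failures with pairwise $e^-\le\sigma$. There are $e^{O(nL)}$ tests. On the event of Proposition 3.1, the probability that some test has such a tuple is at most
$$\exp\{O(nL)+rsa^3+r^2\sigma-\Omega(rn^{1-\gamma/10})\}=o(1).$$
Each test therefore excludes fewer than $r$ members of a separated family. ∎

Call a coloring *saturated* if $\lambda_*>0$ and it has at least $(\lambda_*-o(1))k_0$ top classes, with the error term from the definition of linked pairs.

**Lemma 3.4 (Saturated colorings).** *There are constants $0<\xi\le1/200$ and $0<\vartheta\le\gamma/2$, depending on $x$, such that whp every saturated $C$ has the following property. Only $o(k_0)$ independent $(b+1)$-sets, and at most $n^{2-3\vartheta}$ independent $b$-sets, have fewer than $10\xi a$ vertices in $\Lambda(C)$.*

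*Proof.* We may assume $x>0$. Strict convexity of $\lambda-\psi(\lambda)$ gives $x+\kappa\log(1-\lambda_*)<0$. Fix a set $\Lambda$ of size $(\lambda_*+o(1))n$. For small $\xi$ and $\vartheta$, the two expected counts are then at most $n^{1-4\vartheta}$ and $n^{2-4\vartheta}$. Lemma 1.1(ii) gives the assertion for $b$-sets.

For the other assertion, discard the top classes of size greater than $b+1$. The expected number of the resulting packings is $e^{o(n)}$ by (2.1). By Lemma 1.1(i), all but $n^{0.9}$ of the sets to be counted share no pair with one another or with the packing. For fixed $\varepsilon>0$ and $j=\lceil\varepsilon k_0\rceil$, the expected number of packings together with $j$ such sets is at most $e^{o(n)}(en^{1-4\vartheta}/j)^j=o(1)$. ∎

Fix $\xi$ and $\vartheta$. Let $\mathcal G$ be the event that $\chi(G)\ge k_0-s$ and that Lemmas 1.1(i), 1.2 and 3.4 and Propositions 3.2 and 3.3 hold. We include the two properties (A.1) from which the closure is constructed. Then $\mathbb P(\mathcal G)\to1$. Moreover, **$\mathcal G$ is preserved by adding edges**, since each of its conditions forbids certain configurations of nonedges.

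## 4. Deleting and exchanging one vertex

This section proves (B). Throughout, $H\subseteq V$ has at least $n-s$ vertices and $k\le k_0+s$.

A *$k$-coloring of $H$* is a partition of $H$ into $k$ independent sets, some possibly empty. On $\mathcal G$, discarding empty classes and adding singletons makes it a nearly optimal coloring of $V$. We apply the terminology of Section 3 in this way.

For $v\notin H$, let $y_H(v)$ be the set of nonneighbors of $v$ in $H$. The *density* of a family of subsets of $H$ is its measure under the uniform distribution.

**Lemma 4.1 (Deletion).** *There is a family $\mathcal R_1(H,k)$ of density at most $n^{-\vartheta}$, determined by $G[H]$, such that the following holds on $\mathcal G$. Every coloring $C$ has exceptional sets with $|Z_0(C)|\le ne^{-\sqrt L}$ and $|Z_1(C)|=o(n)$. Suppose that $v\notin H$ and $y_H(v)\notin\mathcal R_1(H,k)$.*

*(i) If $H+v$ has $N$ separated $k$-colorings $C$ with $v\notin Z_0(C)$, then $H$ has at least $n^\vartheta N$ separated $k$-colorings.*

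*(ii) If $H+v$ has a $k$-coloring $C$ with $v\in\Lambda(C)\setminus(Z_0(C)\cup Z_1(C))$, then $H$ has at least $n^\vartheta$ strongly separated $k$-colorings.*

*Proof.* All closures for a coloring $Q$ are taken inside the set that $Q$ colors.

Let $Z_0(Q)$ be the closure, with $d=\lfloor2\sqrt L\rfloor$, of the movable vertices and the classes of deficit greater than $\sqrt L$. By regularity and Lemma 2.1(ii), this initial set has at most $ne^{-\theta\sqrt L}$ vertices for every fixed $\theta$.

If $Q$ is saturated, let $Z_1(Q)$ be the closure, with $d=2$, of the following: the movable vertices, the independent sets of size greater than $b+1$, and the independent $(b+1)$-sets with fewer than $10\xi a$ vertices in $\Lambda(Q)$. Otherwise put $Z_1(Q)=\varnothing$. Lemmas 1.1(i), 1.2(ii) and 3.4 give the stated sizes.

Say that $y\subseteq H$ *hits* a coloring $Q$ of $H$ if either

- $y$ contains at least $0.95a$ vertices of a class of $Q$ or of a center of either closure, or
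- $Q$ is saturated and $y$ contains an independent $b$-set with fewer than $10\xi a$ vertices in $\Lambda(Q)$.

By (1.3) and Lemma 3.4, a uniform $y$ hits $Q$ with probability at most
$$3n^{-0.42}+2^{-b}n^{2-3\vartheta}\le\tfrac12n^{-2\vartheta}.\tag{4.1}$$

*Claim.* Let $C$ color $H+v$, and let $Q$ color $H$. Suppose that $C-v$ is near $Q$ and $v\notin Z_0(C)$, or that $C-v$ is linked to $Q$ and $v\in\Lambda(C)\setminus Z_1(C)$. Then $y_H(v)$ hits $Q$.

In the first case, write $Z=Z_0$ and call a class *big* if its deficit is at most $\sqrt L$. In the second, write $Z=Z_1$ and call the top classes big. The class $T$ of $v$ is big, and we also regard $T-v$ as a big class of $C-v$.

Let $\mathcal J$ consist of the big classes of $C-v$ that are close to no class of $Q$ and are contained in neither $Z(C)$ nor $Z(Q)$. Define $\mathcal J'\subseteq Q$ symmetrically.

Suppose that $y_H(v)$ does not hit $Q$. Since $T-v\subseteq y_H(v)$, the set $T-v$ is close to no class or center of $Q$. Since $T\not\subseteq Z(C)$, it also has fewer than $3\xi a$ vertices in $Z(C)$. Hence $T-v\in\mathcal J$.

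Each $S\in\mathcal J$ has at least $10\xi a$ vertices in big classes of $Q$. This follows from the definition of $Z(Q)$, except for $T-v$ in the second case, where it follows from the definition of hitting. Fewer than $6\xi a$ of these vertices lie in $Z(C)\cup Z(Q)$.

Let $w$ be any other one of them, and let $S'$ be its class in $Q$. If $S'$ were close to a class of $C-v$, that class would differ from $S$. Then $w$ would be movable in $C$, and so would lie in $Z(C)$. Therefore $S'\in\mathcal J'$.

Thus each member of $\mathcal J$ has at least $4\xi a$ vertices in $\bigcup\mathcal J'$, and the symmetric statement also holds. The nonempty family $\mathcal J\cup\mathcal J'$ is pairwise nonclose and has excess at least $2\xi a|\mathcal J\cup\mathcal J'|$. It has $O(n^{1-\gamma/4})$ members in the first case. In the second it has $o(k_0)$ members, all of deficit at most two. Either case contradicts Lemma 1.2(i), and the claim follows.

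Now choose, as a function of $G[H]$, a maximal separated family and a maximal strongly separated family of $k$-colorings of $H$. Let $\mathcal R_1$ consist of the sets $y$ that hit more than a fraction $n^{-\vartheta}$ of either family. On $\mathcal G$, its density is at most $n^{-\vartheta}$ by (4.1) and Markov's inequality. Whenever this bound fails, replace $\mathcal R_1$ by the empty family.

In (i), each $C-v$ is near a member of the first family, and different $C$ give different members. By the claim, $y_H(v)$ hits at least $N$ members. In (ii), $C-v$ is near or linked to a member of the second family, so $y_H(v)$ hits at least one member. Both conclusions follow. ∎

**Lemma 4.2 (Exchange).** *There are families $\mathcal R_2(H,k)$ of density at most $\exp(-n^{\vartheta/5})$, determined by $G[H]$, such that the following holds on $\mathcal G$. Let $\mathcal F$ be a separated family of $k$-colorings of $H'$, where $|H'|>n-s$ and $n^{\vartheta/2}\le|\mathcal F|\le n$. All but $o(n)$ vertices $v\in H'$ have the following property, with $H=H'-v$.*

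*Suppose that $v$ lies in a lower class in at least half the members of $\mathcal F$, that $w\notin H$, and that $y_H(v),y_H(w)\notin\mathcal R_2(H,k)$. Then $H+w$ has at least $|\mathcal F|/4$ separated $k$-colorings.*

*The same holds with "strongly separated" throughout.*

*Proof.* Fix $N\le n$ and one of the two notions of separation. Let $\mathcal A_N$ consist of the sets $y\subseteq H$ for which there are $N$ separated $k$-colorings of $H$, with respective classes $S_1,\dots,S_N\subseteq y$, such that
$$\sum_{z\in H}\alpha_z^2\le n^{-\vartheta/4}N^2,\qquad\alpha_z=\#\{i:z\in S_i\}.$$
Let $\mathcal B_N$ consist of the sets $y$ for which there is no separated family of at least $N/2$ such colorings, each with a class inside $y$, even without the condition on $\alpha$.

If $y\in\mathcal A_N$ and $y'\in\mathcal B_N$, then $\sum_{z\in y\setminus y'}\alpha_z\ge N/2$. By Talagrand's inequality, the smaller of $\mathcal A_N$ and $\mathcal B_N$ has density at most $\exp(-n^{\vartheta/4}/32)$. Let $\mathcal R_2$ be the union of these smaller families over $N$ and both notions of separation.

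Let $\alpha_{vz}$ count the members of $\mathcal F$ in which $v$ and $z$ share a lower class. Proposition 3.2 gives
$$\sum_{v\ne z}\alpha_{vz}^2\le na|\mathcal F|+2\sigma|\mathcal F|^2\le2an^{1-\vartheta/2}|\mathcal F|^2.$$
For all but $o(n)$ vertices $v$ that satisfy the hypothesis, restriction to $H$ therefore gives $y_H(v)\in\mathcal A_N$ for some $N\ge|\mathcal F|/2$. It follows that $y_H(w)\notin\mathcal B_N$. We may thus add $w$ to at least $N/2$ separated colorings of $H$. ∎

## 5. Saving colors by deleting vertices

We now prove (C). One deletion pays for order $L$ exchanges, so almost every deleted vertex can be replaced by a vertex from a class that we wish to eliminate.

**Proposition 5.1.** *Fix $0<\varepsilon<1$ and $K>0$. Let $k\le k_0+s$ and $1\le j\le s/a^2$. Let $W$ be a fixed set of $m$ vertices, where $(1+\varepsilon)ja\le m\le3ja$. For large $n$, with probability at most $e^{-Km}$ the following all hold: $\mathcal G$ occurs, $\chi(G)\le k$, and $V\setminus W$ has no separated family of $n^2$ $(k-j)$-colorings.*

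*Proof.* By symmetry, we may take $W$ to be a uniformly random sequence $v_1,\dots,v_m$ of distinct vertices.

Put $j'=j+\lfloor\varepsilon j/4\rfloor$ and $k'=k-j'$. Fix a $k$-coloring of $G$. By regularity, it has $j'$ classes of size $b$. Let $B$ be their union.

We maintain a set $H'$ and a nonempty separated family $\mathcal F$ of $k'$-colorings of it. Initially $H'=V\setminus B$, and $\mathcal F$ consists of the restricted coloring. At step $i$ we do nothing if $v_i\in B$. Otherwise we delete $v_i$, leaving a set $H_i$. While $B$ has an unprocessed vertex, we then use the first applicable rule.

1. If $|\mathcal F|<n^{\vartheta/2}$, apply Lemma 4.1(i) and keep $\lceil n^\vartheta\rceil$ colorings.
2. If $v_i$ lies in a top class in more than half the members, apply Lemma 4.1(ii) and keep $\lceil n^\vartheta\rceil$ strongly separated colorings.
3. Otherwise process the next vertex $w\in B$. If $y_{H_i}(w)\in\mathcal R_2(H_i,k')$, *abandon* $w$ and restrict $\mathcal F$ to $H_i$. If not, insert $w$ by Lemma 4.2, preserving strong separation when it is present, and keep $\lceil|\mathcal F|/4\rceil$ colorings.

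Once $B$ has been processed, we apply Lemma 4.1(i) until $|\mathcal F|\ge n^2$.

Two kinds of step are wasted, and in them we only restrict $\mathcal F$. Step $i$ is *rare* if $v_i\notin B$ and $y_{H_i}(v_i)\in\mathcal R_1(H_i,k')\cup\mathcal R_2(H_i,k')$. It is *exceptional* if one of the following holds:

- $v_i\in B$;
- $v_i\in Z_0(C)\cup Z_1(C)$ for at least half the members $C\in\mathcal F$;
- $v_i$ is one of the $o(n)$ exceptions in Lemma 4.2;
- rule 2 applies although $\mathcal F$ is already strongly separated.

*Exceptional steps.* In the last case, the members of $\mathcal F$ are pairwise far. The fraction of them with $v\in\Lambda(C)$ then has mean at most $0.28$ and variance $o(1)$ for uniform $v$. Thus, given $G$ and the earlier steps, each step is exceptional with probability $o(1)$. There are at least $\varepsilon m/10$ exceptional steps with probability at most $2^mo(1)^{\varepsilon m/10}$.

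*Rare steps.* Condition on the sequence $(v_i)$. Fix the $j'$ classes forming $B$, the steps at which vertices of $B$ are inserted or abandoned, and a proposed set of rare steps. These data determine every $H_i$.

Expose the vertices of $W\setminus B$ last, in reverse order. Each proposed step is rare with conditional probability at most $2n^{-\vartheta}$, also after conditioning on the classes of $B$ being independent. Summing over the data, there are at least $\varepsilon m/10$ rare steps with probability at most
$$\mu_b^{j'}\,6^m(2n^{-\vartheta})^{\varepsilon m/10}=e^{-\Omega(mL)}.$$

*Abandoned vertices.* Use the same union bound, but expose the vertices of $B$ last, in their order of processing. More than $\varepsilon j/4$ of them are abandoned with probability at most $n^{O(m)}\exp(-\varepsilon jn^{\vartheta/5}/4)$.

The three probabilities sum to less than $e^{-Km}$. Suppose that none of the three events occurs.

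Between two uses of rule 1 there are $\Omega(L)$ uses of rule 3. The same holds between two uses of rule 2, since strong separation is lost only through rule 1. Rule 3 is needed $j'b\le(1+\varepsilon/4)ja$ times. Each step of the final stage multiplies $|\mathcal F|$ by at least $n^\vartheta/2$. The procedure therefore finishes within
$$(1+\varepsilon/4)ja+O(1+m/L)+\varepsilon m/5<m$$
steps. Give each abandoned vertex its own class, and restrict to $V\setminus W$. ∎

The freedom to choose $K$ lets the deleted vertices depend on the lists.

**Corollary 5.2.** *Fix $0<\varepsilon,\rho<1$, and put $\tau=\lfloor(1-\varepsilon)a\rfloor$. Whp the following holds. Let $1\le j\le s/a^2$ and $(1+\varepsilon)ja\le t\tau\le3ja$, and let $U_1,\dots,U_t$ be any sets of size at least $\rho n$. Then there are disjoint independent $\tau$-sets $W_i\subseteq U_i$ such that $V\setminus\bigcup W_i$ has $n^2$ separated $(\chi(G)-j)$-colorings.*

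*Proof.* Fix $k\le k_0+s$, $j$ and $t$, and put $m=t\tau$. Call a tuple of disjoint $\tau$-sets *bad* if all of the following hold: $\mathcal G$ occurs, each $W_i$ is independent, some $k$-coloring of $G$ gives the $m$ vertices distinct colors, and $V\setminus\bigcup W_i$ has no $n^2$ separated $(k-j)$-colorings.

Adding any edges inside the $W_i$ then produces the event in Proposition 5.1. A fixed tuple is therefore bad with probability at most $2^{-t\binom\tau2}e^{-Km}$. By Markov's inequality, whp there are at most $n^4\mu_\tau^te^{-Km}$ bad tuples for every $k$, $j$ and $t$.

Now fix an optimal coloring. Choose the $W_i\subseteq U_i$ successively, avoiding the classes already met and meeting each class at most once. Lemma 1.1(iii) gives at least $(\rho/3)^m\mu_\tau^t$ choices. For large $K$, one of them is not bad. ∎

**Corollary 5.3.** *There is a constant $h_0$ such that whp every set of at least $n/(20a)$ vertices contains an independent $h_0$-set $W$ for which $V\setminus W$ has $n^2$ separated $\chi(G)$-colorings.*

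*Proof.* Take $h_0=\lceil3/\vartheta\rceil$, and apply Lemma 4.1(i) along a random sequence of $h_0$ vertices. At each step, the vertex lies in $Z_0(C)$ for at least half the current colorings with probability $O(e^{-\sqrt L})$. The step is rare with probability $O(n^{-\vartheta})$, because $G[H]$ determines $\chi(G)$ up to $h_0+1$ possibilities.

Thus whp at most $n^{h_0}e^{-\sqrt L/2}$ sets fail. By Lemma 1.1(iii), each set in the statement contains $\Omega((n/a)^{h_0})$ independent $h_0$-sets, which is more. ∎

## 6. Completing a partial list coloring

This section colors leftover vertices that still have long lists.

**Lemma 6.1.** *Assume the conclusion of Lemma 1.1(iii), and let $n^{0.9}\le\ell\le n$. Suppose that each $v\in R\subseteq V$ distributes weights $y_{vc}\le1/\ell$, of total one, over colors $c$ from a palette of size at most $n^2$. If every color has load*
$$\sum_{v\in R}y_{vc}\le2\log_2\ell-30\log_2a,$$
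*then $G[R]$ has a proper coloring in which each vertex receives a color of positive weight.*

*Proof.* Put $\tau=\lfloor2\log_2\ell-20\log_2a\rfloor$. Every set of at least $\ell/a^5$ vertices contains an independent $\tau$-set.

Consequently, any nonnegative vector with entries at most $2a^3/\ell$ and sum at most $\tau-1$ is the vector of marginals of a random independent set. To see this, repeatedly subtract the largest possible multiple of the indicator of an independent $\tau$-set in the support. Once the support has fewer than $\ell/a^5$ vertices, use singletons. The coefficients sum to at most $1-1/\tau+2/a^2\le1$.

Reserve each color with probability $1/a$. By Chernoff's inequality, we may assume that every vertex has reserved weight between $1/(2a)$ and $2/a$. Rescale its unreserved weights to have sum $1-a^{-3}$. This increases each load by at most three.

Process the unreserved colors in any order. Let $r_v\ge a^{-3}$ be one minus the processed weight of $v$. Give the current color $c$ to a random independent set that contains each uncolored $v$ with probability $y_{vc}/r_v$. This is possible as long as
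$$D_c:=\sum_{v\text{ uncolored}}y_{vc}/r_v\le\tau-1.$$

For every color, reserved or not, $D_c$ is a martingale starting at its load. Its increments are at most $2a^4/\ell$, and its total conditional variance is at most $2a^{11}/\ell$. By Freedman's inequality, with positive probability no $D_c$ ever rises by one.

The process then finishes with every $r_v=a^{-3}$. Each reserved color receives total weight at most $a^{-2}$ from the uncolored vertices, while each such vertex has reserved weight at least $1/(2a)$. Hall's theorem gives these vertices distinct reserved colors. ∎

## 7. Coloring from arbitrary lists

*Proof of the main theorem.* Assume all the preceding high-probability conclusions. Put $k=\chi(G)$, and fix lists $\mathcal L(v)$ of size $k$. Let $V_c=\{v:c\in\mathcal L(v)\}$.

Call the $k$ colors with the largest sets $V_c$ *primary*, and the others *secondary*. Let $m_v$ be the number of secondary colors in $\mathcal L(v)$. This is also the number of primary colors missing from $\mathcal L(v)$. Let $\ell_1$ count the secondary colors with $|V_c|>0.9n$, and put
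$$\ell_*=\lceil n^{1-3\gamma}\rceil,\qquad\ell=\max\{\ell_1,\ell_*\},\qquad V_1=\{v:m_v\ge2\ell\}.$$

In the first two cases below, we replace some number $\ell'$ of primary colors by blanks. The blanks and the remaining primary colors form $k$ *slots*. A slot *fails* $v$ if it is blank or its color is not in $\mathcal L(v)$. Colors that occupy no slot are *free*.

The number $\ell_v$ of slots failing $v$ equals the number of free colors in $\mathcal L(v)$, and $\ell'\le\ell_v\le m_v+\ell'$. We shall match the slots with the classes of a $k$-coloring. The set $R$ of vertices failed by their slot will then receive free colors by Lemma 6.1.

### Case 1: $|V_1|\ge0.01n$

Take $\ell'=\ell_*$, and fix $V_1'\subseteq V_1$ of size $\lceil0.01n\rceil$. Each $v\in V_1'$ has at least $m_v/2\ge\ell_v/3$ secondary colors with $|V_c|\le0.9n$. Let it spread its weight evenly over them. Every other vertex spreads its weight evenly over all its free colors.

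Match the slots uniformly at random with the classes of an optimal coloring. Then $\mathbb P(v\in R)=\ell_v/k$. A secondary color with $|V_c|\le0.9n$ has expected load at most $(0.93+o(1))n/k$. Every other free color has expected load at most $0.99n/k$.

A transposition changes a load by at most $6a/\ell_*$. By Azuma's inequality, some matching makes every load at most $0.99a+1$. Lemma 6.1 applies with parameter $\ell_*/3$.

### Case 2: $|V_1|<0.01n$ and $\ell_1\ge\ell_*$

Every primary color now has $|V_c|>0.9n$, and so $\ell=\ell_1\le k/9$. Write $\ell=n^{1-\theta}$, where $(\log a)/L\le\theta\le3\gamma$. Take $\ell'=\ell$. By Lemma 6.1 with uniform weights, it suffices to arrange that
$$\sum_{v\in R}1/\ell_v\le(1-16\theta)a.\tag{7.1}$$

There are $2\ell$ free colors with $|V_c|>0.9n$, so at least $0.6n$ vertices have $\ell_v\ge1.5\ell$. Hence
$$V_2=\{v:1.5\ell\le\ell_v\le3\ell\}$$
has at least $0.59n$ vertices.

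Select $qk$ slots at random, where $qk=\lfloor c_0e^{-39}k/3\rfloor$. By Chernoff's inequality, we may assume that each $v$ is failed by $(1\pm n^{-0.4})q\ell_v$ selected slots. For $v\in V_2$, we may also assume that at least $q\ell_v/4$ of these slots are not blank.

For each selected slot $c$, let $f_c(v)=1/\ell_v$ if $c$ fails $v$, and $f_c(v)=0$ otherwise. Put $U_c=V_2\setminus V_c$ for a color and $U_c=\varnothing$ for a blank. Let $\delta$ be $300\theta/q$, rounded up to a multiple of $1/n$. Since $\gamma$ is small, $\delta<1$.

By Corollary 5.3 and Proposition 3.3, some $k$-coloring $C$ of all but $h_0$ vertices passes every test $(U_c,f_c,\delta)$. Put those $h_0$ vertices in $R$.

Let $\eta_c$ be the density of $U_c$ in $A=V\setminus\Lambda(C)$, so that $\sum_c\eta_c\le3\ell$. Assign distinct suitable classes to the selected slots greedily, in decreasing order of $\eta_c$. There are always enough classes:

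- If $\delta^2\eta_ca\le1$, then (3.2) exceeds $qk$.
- Otherwise $\eta_c>1/a$, so at most $3an^{1-\theta}$ slots precede $c$. Also $\theta=\Omega(a^{-1/2})$, and $39\kappa\delta^2\le\theta/100$ because $\gamma$ is small. Hence (3.2) is at least $n^{1-\theta/50}>3an^{1-\theta}$.

Since $|V_2\cap A|\ge0.31n$, summing (3.1) shows that these classes contribute at most $(b+1)q-0.07q\delta b+o(1)$ to (7.1).

Match the remaining slots and classes uniformly. Each of their vertices is failed with probability $(1+O(n^{-0.4}))\ell_v/k$. Their expected contribution is therefore at most $n/k-qb+o(1)$. For some matching, the total is at most
$$a+1-21\theta b\le(1-16\theta)a,$$
as required.

### Case 3: $|V_1|<0.01n$ and $\ell_1<\ell_*$

By the pigeonhole principle, there is $\ell_0\in[2\ell_*,n^{1-2\gamma}]$ such that only $o(n)$ vertices satisfy $\ell_0<m_v\le a^4\ell_0$. Put
$$V_0=\{v:m_v\le a^4\ell_0\},\qquad U_c=V_0\setminus V_c,\qquad\eta_0=\gamma/10^4.$$
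Then $|V_0|\ge0.99n$.

Call a color *dense* if $|U_c|\le\eta_0|V_0|$. A nondense primary color is missing from at least $\eta_0n/2$ lists with $m_v\le\ell_0$, so there are $O(\ell_0)$ such colors.

Form a set $D$ from the dense primary colors by adding dense secondary colors, until either $|D|=k$ or none remain. Then $j:=k-|D|=O(\ell_0)$, and each vertex of $V_0$ misses at most $2a^4\ell_0$ colors of $D$. Call $c\in D$ *special* if $|U_c|>n/(20a)$. There are at most $40a^5\ell_0$ special colors.

**Using the colors outside $D$.** We first find a set $W$ of size $O(a\ell_0)$, colored from its lists with colors outside $D$, such that $V\setminus W$ has a $|D|$-coloring. If a special color exists, we require $n^2$ separated such colorings.

If $j=0$ and no color is special, take $W=\varnothing$. If $j=0$ and $c$ is special, every vertex of $U_c$ has a color outside $D$. We then apply Corollary 5.3 inside $U_c$.

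Suppose that $j\ge1$. Then no color outside $D$ is dense. For each $v\in V_0$, retain exactly $j$ of its colors outside $D$. Define the *mass* of a color as the fraction of $V_0$ that retains it. The masses sum to $j$, and each is at most $1-\eta_0$.

Put $\rho=\eta_0/10$. We form disjoint groups of colors, each covering at least a fraction $\rho$ of $V_0$. A color of mass at least $\rho$ forms a group by itself. Build each further group by adding colors that have at least half their mass outside the set it already covers. Such a group is completed with mass at most $4\rho$.

When this procedure stops, every unused color has more than half its mass in one set of density less than $\rho$. The unused colors and the unfinished group therefore have total mass at most $4\rho j$. The number of completed groups is at least
$$\frac{(1-4\rho)j}{1-\eta_0}\ge\Bigl(1+\frac{\eta_0}2\Bigr)j.$$
Apply Corollary 5.2, with $\varepsilon=\eta_0/10$, to the sets covered by $t=\lceil(1+\eta_0/2)j\rceil$ groups. Color each independent set $W_i$ with colors from its own group. This gives $W$.

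**Matching the colors in $D$.** For $c\in D$, put $f_c(v)=1/m_v$ if $v\notin V_0\cup V_c$, and $f_c(v)=0$ otherwise. Then
$$\sum_{c\in D}f_c(v)\le(1+o(1))\mathbf 1_{v\notin V_0}.$$
The *cost* of giving color $c$ to a class $S$ is $\sum_{v\in S}f_c(v)$.

By Proposition 3.3, choose a $|D|$-coloring of $V\setminus W$ that passes $(U_c,f_c,1)$ for every special $c$. By (3.2), each special color has more than $n^{1-\gamma/20}$ suitable classes. We can thus give the special colors distinct suitable classes. Each such class avoids its set $U_c$, and (3.1) bounds their total cost by $0.02a$.

There remain $k'=(1-o(1))k$ colors and equally many classes. Join $c$ to $S$ if $S\cap U_c=\varnothing$. Each color misses at most $n/(20a)$ classes, and each class misses at most $2a^5\ell_0$ colors. The minimum degree is therefore at least $0.9k'$.

It follows that any $p$ colors and $p'$ classes span at least $k'(p+p'-k')/2$ edges. By the max-flow min-cut theorem, there is a fractional perfect matching with entries at most $2/k'$. Hence some perfect matching has cost at most $(2+o(1))\,0.01n/k'\le0.03a$.

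Color every vertex that accepts the color of its class. The leftover set $R$ is disjoint from $V_0$ and satisfies $\sum_{v\in R}1/m_v\le0.05a$. Each $v\in R$ still has at least $m_v-O(a\ell_0)\ge m_v/2$ colors that are outside $D$ and unused on $W$. With uniform weights on these colors, every load is at most $0.1a$. Lemma 6.1 completes the coloring.

In all three cases $G$ can be colored from the lists. Hence $\operatorname{ch}(G)=\chi(G)$. ∎

## Appendix A. Uniform estimates for independent sets

### A.1. Proof of Lemma 1.1

Let $t\in\{b,b+1\}$. By (1.2), the expected number of nonclose pairs of independent $t$-sets sharing at least two vertices is $O(\mu_t^2a^4/n^2)$. The expected number of distinct close pairs is at most
$$\mu_t\sum_{i\ge1}(an2^{-0.95a})^i\le\mu_tn^{-0.9+o(1)}.$$
We have $\mu_{b+1}\le n^{1.4+o(1)}$ and $\mu_{b+2}\le n^{0.4+o(1)}$. Markov's inequality and (1.1) now give (i).

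For any family of $b$-sets, these estimates give $\Delta\le n^{2.8+o(1)}$. By Chebyshev's inequality, the total number of independent $b$-sets is whp within $n^{1.95}$ of its mean. By Janson's inequality, the number with at least $y$ vertices in $\Lambda$ falls $n^{1.95}$ below its mean with probability at most $\exp(-n^{1.1-o(1)})$. Take a union bound and subtract to obtain (ii).

In (iii), a fraction $1-o(1)$ of the $\tau$-sets meet each part at most once. For their count $X$,
$$\frac{\Delta}{(\mathbb EX)^2}\le2\sum_{r=2}^\tau a^{2r}2^{\binom r2}|A|^{-r}=O(a^4/|A|^2).$$
Janson's inequality permits a union bound over the $e^{O(nL)}$ sets and partitions. ∎

### A.2. Proof of Lemma 1.2

First moments, using (1.1) and (1.3), show that whp all independent sets $S,T$ of deficit at most $2\sqrt L$ satisfy
$$|S^+\setminus S|\le6\sqrt L,\qquad |S\cap T|\notin(\xi^2a,\,0.95a).\tag{A.1}$$
Indeed, the expected numbers of violations are at most $n^{(2-2.52)\sqrt L+O(1)}$ and $n^{O(\sqrt L)}e^{-\Omega(L^2)}$.

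For (i), take a minimal counterexample, with $j$ members. By (A.1), $j>2/\xi$. By minimality, every subfamily of $i$ members, including the whole family, has excess at most $2\xi ia$. We can therefore order the members so that each has at most $4\xi a\le0.02a$ *old* vertices, meaning vertices of earlier members.

Expose the members in this order. Call a vertex *heavy* if it lies in more than $n^{0.1}$ earlier members. There are at most $n^{0.9}$ heavy vertices. List the old vertices of the next member with the heavy ones last.

An old vertex that shares no earlier member with a preceding vertex of this list has at most $ja$ choices. Any other old vertex has at most $n^{0.9}+a^2n^{0.1}$ choices, and its known nonedges increase the probability of independence by at most $2^{0.02a}=n^{0.04}$. Each set of $r$ old vertices has at least $r!/2^r$ such listings.

The conditional expected number of choices for a member of size $t$ with $r$ old vertices is thus at most
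$$4^t\mu_t\rho^r\le n^{d+6}\rho^r,\qquad\rho=ja/n+n^{-0.05}\le2e^{-C_\xi d}.$$
The numbers $r$ sum to the excess. The expected number of minimal counterexamples with $j$ members is therefore at most $(a^2n^{d+6}\rho^{\xi a})^j\le n^{-j}$, for large $C_\xi$. This proves (i).

For (ii), start with $Z=X$. Suppose that an independent set $T\subseteq H$ of deficit at most $d$ has at least $3\xi a$ vertices in $Z$ and is close to no center. Make the first such $T$ a center, add $T^+\cap H$ to $Z$, and repeat.

The first $j$ centers have excess at least $3\xi aj-|X|-6j\sqrt L$. By (i), the process stops with $j\le|X|/(\xi a)$, and so $|Z|\le3|X|/\xi$. Finally, an independent set close to a center $T$ is contained in $T^+$. ∎

## Appendix B. Profiles and overlaps

### B.1. Proof of Lemma 2.1

Put the classes of $P\sim\pi_M$ in random order. The values $i=b-|S|$ are then independent samples from
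$$p_i\propto\frac{z^i}{(b-i)!\,2^{\binom{b-i}2}}\qquad(0\le i<b),$$
conditioned on their sum. Choose $z$ so that this sum is its mean. With $\lambda=|M|/k$, equation (0.2) and admissibility give
$$\bar m=\frac{\kappa-x}{1-\lambda}-1+o(1)\in[1.48,\,2.49].$$

The ratio $\varrho(i)=(i+1)p_{i+1}/p_i$ is proportional to $(i+1)(b-i)2^{-i}$. It is nonincreasing and has mean $\bar m$. For $F(\theta)=\mathbb Ee^{\theta i}$, we have $F'(\theta)=e^\theta\,\mathbb E[\varrho(i)e^{\theta i}]$. Chebyshev's association inequality, followed by integration, gives
$$F(\theta)\le\exp\{\bar m(e^\theta-1)\}\quad(\theta\in\mathbb R),\qquad\text{and hence}\quad p_0\le e^{-\bar m}.\tag{B.1}$$

Some $i\le4$ has $p_i\ge1/10$. Then $\varrho(i)\le25$, so $\varrho(0)=O(1)$ and $p_0=\Omega(1)$. This proves (ii).

Also $p_1\ge\bar mp_0$. The local limit theorem therefore shows that the conditioning event has probability at least $1/n$. Hoeffding's inequality gives (i).

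For (iii), we use three bounds:
$$E(\beta)\le\begin{cases}2.5\beta,&\beta\le0.2,\\ e^{-\bar m}+(\bar m-1)\beta\le0.09+1.5\beta,&0.2\le\beta\le0.6,\\ \dfrac{1-\beta}{0.7}\Bigl(\log\dfrac1{1-\beta}+0.79\Bigr),&\beta\ge0.6.\end{cases}$$
The last follows by applying Jensen's inequality and (B.1), with $\theta=0.7$, to the complementary mass $p-p'$.

The function $\psi$ is concave, with $\kappa\psi(0.2)>0.51$ and $\kappa\psi(0.6)>1.05$. This settles the first two ranges. In the third range, use $0.7\kappa>2$ and $\log\frac1{1-\beta}>0.91$. ∎

### B.2. The cell expansion

For $0.95a\le r\le u+2$, put
$$g(r)=\log\mu_r-L-2\log\binom{\lfloor u+2\rfloor}r.$$
The ratio of consecutive $\mu_r$ shows that $g$ is decreasing. By (1.1), $g(u-d)=(d+o(1+|d|))L$ for $d\le2\sqrt L$. Write $(m)_J$ for the falling factorial, and note that
$$m^J/(m)_J\le\exp\{J-m\psi(J/m)\}.\tag{B.2}$$

**Lemma B.1.** *Let $C$ be a fixed packing. Let $Q$ be a uniform partition of a set of $m\ge n^{0.99}$ vertices, with prescribed class sizes at most $u+2$. Let $w$ count the vertex pairs inside cells, and let $y$ count the vertices in cells that are not large. Let $\mathcal E$ be the event that the large cells have sizes $r_1,\dots,r_h$, where $J=\sum r_i\le(1-3/a)m$. Then*
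$$\mathbb E[2^we^y;\mathcal E]\le e^{O(a^8)}\frac{a^h}{h!}\frac{m^J}{(m)_J}\prod_{i=1}^hn\Bigl(\frac nm\Bigr)^{r_i}e^{-g(r_i)}.\tag{B.3}$$
*If $w'$ counts only the pairs inside cells that are not large, then $\mathbb E2^{w'}\le e^{O(a^8)}$.*

*Proof.* Sum over the possible cells, which are disjoint subsets of members of $C$, and over the classes of $Q$ containing them. Prescribed cells of sizes $r$ lie in prescribed classes $T$ with probability at most
$$\frac{\prod(|T|)_r}{(m)_{J+y}}\le\frac{\prod(|T|)_r}{(m)_J\,(m/a)^y}.$$

After the factor $m^J/(m)_J$ is extracted, the choices for one large cell of size $r$ have total weight at most
$$n^2\binom{\lfloor u+2\rfloor}r^2r!\,2^{\binom r2}m^{-r}=n(n/m)^re^{-g(r)}.$$
Cells of equal size are unordered, which supplies a factor at most $a^h/h!$.

The choices for one other cell have total weight at most $\sum_rm^2(ea^3)^r2^{\binom r2}m^{-r}=O(a^8)$, by (1.2). Summing over unordered collections of such cells exponentiates this bound. Prescribing only these cells gives the last assertion. ∎

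### B.3. Proof of Lemma 2.3

There are only $e^{O(a^2)}$ profiles or multisets of cell sizes, so we may fix them. A large cell between two different classes produces a movable pair. Hence two $\sigma$-regular colorings have at most $2\sigma$ large cells that are not shared classes.

**(i)** By concavity of $\log\mu_t$, (0.2) and (1.1), the logarithm of the expected number of colorings with a given $k$-class profile is at most
$$k(1+\kappa+o(1))L-n-k\log k+O(k\log a)=o(n).$$
Fix $C$, and apply (B.3) with $m=n$ and $Q=C'$.

Suppose that $C'$ has $\lambda k$ top classes. Suppose that the large cells lie in $\nu k$ of its top classes and in a fraction $\beta$ of its lower classes. A large cell of size $r$ in a class $T$ has $g(r)\ge g(|T|)$. Classes of deficit greater than $\sqrt L$ have total deficit $o(k)$.

By (0.2), the mean deficit $\bar d$ of the lower classes satisfies $x\lambda+(1-\lambda)\bar d=\kappa+o(1)$. The classes containing large cells have total deficit at least
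$$k\bigl[x\nu+(1-\lambda)(\beta\bar d-E(\beta))-o(1)\bigr].$$
By (B.2) and (B.3), the expected number of pairs is therefore at most $e^{-n\varphi+o(n)}$, where
$$\varphi=\psi\bigl(\nu+(1-\lambda)\beta\bigr)-(1-x/\kappa)(\nu-\beta\lambda)-(1-\lambda)E(\beta)/\kappa.$$

This function is strictly concave in $\nu\in[0,\lambda]$. Put $\varphi_0=(1-\lambda)(\psi(\beta)-E(\beta)/\kappa)$. At the two endpoints,
$$\varphi|_{\nu=0}\ge\varphi_0+(1-x/\kappa)\beta\lambda,\qquad\varphi|_{\nu=\lambda}=\varphi_0+(1-\beta)\bigl(\psi(\lambda)-\lambda+x\lambda/\kappa\bigr).$$
Since $\lambda\le\lambda_*+o(1)$, Lemma 2.1(iii) shows that $\varphi$ is bounded away from zero unless $(\beta,\nu)$ approaches $(0,0)$, $(0,\lambda_*)$ or $(1,\lambda)$.

The third possibility gives more than $(1-\delta_0)k$ large cells. The second, when $\lambda_*>0$, gives a linked pair.

Consider the first possibility. The factor $e^y$ in (B.3) shows that configurations with $y=\Omega(n)$ contribute $e^{-\Omega(n)}$. Otherwise, the expansion prescribes the classes of only $o(n)$ vertices, and the rest remain uniformly distributed. A deviation of $|\Lambda(C)\cap\Lambda(C')|$ from $|\Lambda(C)||\Lambda(C')|/n$ by $\Omega(n)$ then has conditional probability $e^{-\Omega(n)}$. The remaining pairs are far.

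**(ii)** Let $j=|C'\setminus C|$, so that $\sigma a^{10}\le j\le2\delta_0k$. Let $R$ be the union of these $j$ classes, and put $m=|R|$. By Lemma 2.1(ii) and Jensen's inequality, their total deficit satisfies
$$D\le j(\log(k/j)+O(1)).$$
In particular, $0.99ja\le m\le ja$.

Given $C$, the set $R$ is a union of at most $2j$ of its classes. Bound the contribution of the at most $2\sigma$ large cells in $R$ by $2^{\sigma a^2}$, and apply the last assertion of Lemma B.1 to the other cells. Conditionally on $C$ being proper, the expected number of choices of $C'$ is at most
$$e^{O(a^8)}2^{\sigma a^2}(ek/j)^{2j}\,n^{D+2j}(m/n)^m\le\exp\{-m(0.6\log(n/m)-O(1))\}.$$
Here we used (1.1) and $jL\le0.36m$. For small $\delta_0$, the bound is at most $e^{-m}$. Sum over $j$ and $m$, and apply Lemma 2.2(ii).

**(iii)** Fix an admissible $M$ and any packing $C_0$. Apply (B.3) to $C_0$ and $Q\sim\pi_M$, restricted to $h\le k/100$ large cells.

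Every cell has size at most $b$, so each large cell has $g(r)\ge(x+1-o(1))L$. Also $m\ge(1-\lambda_*-o(1))n$, and the bounds on $\lambda_*$ give
$$x+1+\kappa\log(1-\lambda_*)\ge2/5.$$
Finally, $m^J/(m)_J\le e^{J^2/m}\le n^{0.041h}$. Each large cell thus contributes at most $n^{0.65}$. Since $w/a^2\le h+y$, summing over $h$ gives
$$\mathbb E\bigl[2^we^{w/a^2};\,h\le k/100\bigr]\le\exp(n^{0.66}).$$

For $C=(M,P)$ and $C'=(M',P')$, the quantity $e^-(C,C')$ is the number of pairs common to $P'$ and $C$, plus the number common to $P$ and $M'$. For a far or linked pair, each of these two comparisons has $o(k)$ large cells. Apply the last estimate first to $P'$ and then to $P$. Lemma 2.2(i) completes the proof. ∎
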